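# Every Banach space contains a quasi-greedy basic sequence, and Elton's constant is 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the constants $K(\delta)$ in Elton's near-unconditionality theorem are uniformly bounded, and that $\sup_\delta K(\delta)=2$. Every normalized weakly null sequence has a $(2+\varepsilon)$-quasi-greedy subsequence, and the constant $2$ is optimal. Every infinite-dimensional Banach space contains a $(1+\varepsilon)$-quasi-greedy basic sequence. These results answer questions of Dilworth, Odell, Schlumprecht and Zsák. The main tool is a matching theorem for coloured fronts, which we derive from the well-quasi-ordering of labelled trees.

## 1. Introduction

Scalars are real or complex. For a basic sequence $(y_i)$ and $x=\sum a_iy_i$, write $P_Ex=\sum_{i\in E}a_iy_i$, $P_n=P_{\{1,\dots,n\}}$ and $P_0=0$. Let $0<\delta\le1$. A finite set $A$ is *$\delta$-greedy* for $x$ if $|a_i|\ge\delta|a_j|$ for all $i\in A$ and $j\notin A$. The sequence is

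- *$C$-suppression unconditional* if $\|P_E\|\le C$ for all finite $E$;
- *$C$-quasi-greedy* [KT] if $\|P_Ax\|\le C\|x\|$ whenever $A$ is $1$-greedy for $x$;
- *$\delta$-near-unconditional with constant $C$* if its basis constant is at most $C$, and $\|P_Ex\|\le C\|x\|$ whenever $\sup|a_i|\le1$ and $|a_i|\ge\delta$ on $E$.

### Previous results

A normalized weakly null sequence need not have an unconditional subsequence [MR], and a Banach space need not contain an unconditional basic sequence [GM]. One therefore asks how much unconditionality can always be found. Lopez-Abad and Todorcevic [LT1, LT2] studied this question through Nash-Williams' theory of fronts and barriers. Their examples in [LT2] show that, for projections onto a prescribed family of sets, one cannot go essentially beyond the Schreier family.

The situation is different for sets that depend on the vector. Elton [E] proved that every normalized weakly null sequence has a $\delta$-near-unconditional subsequence. Let $K(\delta)$ be the infimum of the constants that can always be achieved. The best known bounds were
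$$K(\delta)=O(1+\log(1/\delta))\qquad\text{and}\qquad \sup_\delta K(\delta)\ge 5/4,$$
from [DKK] and [DOSZ] respectively. Dilworth, Odell, Schlumprecht and Zsák [DOSZ] posed the following problems.

1. Is $\sup_\delta K(\delta)$ finite?
2. Does every normalized weakly null sequence have a quasi-greedy subsequence? Does every infinite-dimensional Banach space contain a quasi-greedy basic sequence?
3. Is there an absolute $C$ such that every sequence equivalent to the unit vector basis of $c_0$ has a $C$-unconditional subsequence?

The second part of (2) is also Problem 9 of the survey [AAT]. Problem (2) was known to have a positive answer for weakly null sequences with a spreading model not equivalent to the basis of $c_0$. This is due to Dilworth, Kalton and Kutzarova [DKK] with constant $3+\varepsilon$, and to Causey and Dilworth [CD] with constant $1+\varepsilon$.

### New results

We solve all three problems, with optimal constants. Say that a basic sequence has property $Q(\delta,C)$ if its basis constant is at most $C$ and $\|P_Ax\|\le C\|x\|$ whenever $A$ is $\delta$-greedy for $x$. Such a sequence is both $C$-quasi-greedy and $\delta$-near-unconditional with constant $C$.

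**Theorem A.** *Let $(x_i)$ be a normalized weakly null sequence, $0<\delta\le1$ and $\varepsilon>0$. Then $(x_i)$ has*

1. *a subsequence with property $Q(\delta,2+\varepsilon)$;*
2. *a normalized block sequence with property $Q(\delta,1+\varepsilon)$.*

Since $\delta$ is arbitrary, the same holds for semi-normalized sequences.

**Theorem B.** *For every $C<2$ there are $\delta>0$ and a normalized sequence equivalent to the unit vector basis of $c_0$, no subsequence of which is $C$-quasi-greedy or $\delta$-near-unconditional with constant $C$.*

**Corollary C.** *Let $\varepsilon>0$.*

1. *$\sup_{\delta}K(\delta)=2$.*
2. *Every infinite-dimensional Banach space contains a normalized $(1+\varepsilon)$-quasi-greedy basic sequence.*
3. *Every sequence equivalent to the unit vector basis of $c_0$ has a $(2+\varepsilon)$-suppression unconditional subsequence, and $2$ is optimal.*

In (2) one cannot take $\varepsilon=0$, by [GM] and the fact that $1$-quasi-greedy bases are unconditional [AA]. There is also a dual result.

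**Theorem D.** *Let $(x_i)$ be a normalized weakly null sequence in $X$, and let $\delta,\varepsilon>0$. There is a basic subsequence $(y_i)$ such that $|f(P_Ex)|\le(2+\varepsilon)\|x\|$ whenever $x\in[y_i]$, $f\in B_{X^*}$, and $|f(y_i)|\ge\delta$ for all $i\in E$.*

Theorem D gives
$$\|P_Ex\|\le(2+\varepsilon)\|x\|+\delta\sum_{i\in E}|a_i|\qquad\text{for all finite }E.$$
This removes the logarithmic loss from the convex unconditionality theorem of [AMT]. Theorem D also shows that a normalized weakly null sequence in $\ell_\infty(\Gamma)$ whose nonzero values have modulus at least $\delta$ has a $(2+\varepsilon)$-suppression unconditional subsequence. This was known with a constant depending on $\delta$ [Ar, GOW].

### Method and tools

The logarithm in Elton's theorem comes from treating each dyadic range of coefficients separately. We regard the coefficients as colours and match all colours at once. Theorem 3.1 says that some member $s$ of any finitely coloured front splits into two parts, such that every subset of either part is the intersection of $s$ with a member that colours it in the same way. The two parts account for the constant $2$. Precursors of this theorem are the Matching Lemma of [DOSZ] and the theorem on hereditary traces in [LT1, LT2].

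We use Theorem 2.1 below and Nash-Williams' partition theorem for fronts. We also use standard facts on basic sequences, spreading models and $\ell_1$, which can be found in [AK].

## 2. A doubling theorem for labelled trees

A *tree* is a countable partially ordered set with a least element (the root) and no infinite chains, in which the predecessors of each node form a chain. A *branch* is a maximal chain. The *cone* at $t$ is $T_t=\{u:u\ge t\}$. As there are no infinite chains, we may argue by induction, assuming a statement for the cones at the children of the root.

A *labelling* is a map from a tree to a finite set. A *morphism* of labelled trees is a label-preserving map $\phi$ such that $u<v$ implies $\phi(u)<\phi(v)$. It need not be injective or preserve the root. We write $S\le T$ if there is a morphism $S\to T$. We say "$c$-morphism" when the labelling $c$ needs to be specified.

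A quasi-order is a *well-quasi-order* (wqo) if every infinite sequence $(z_i)$ has $z_i\le z_j$ for some $i<j$. A wqo has no infinite strictly decreasing sequence of downward closed subsets.

**Theorem 2.1** (Nash-Williams [NW2], Laver [L, §2]). *The trees labelled by a fixed finite set are well-quasi-ordered by $\le$.*

Laver's theorem is stronger. It allows trees of height at most $\omega$, with labels in any better-quasi-order, and it produces injective meet-preserving maps. We apply it to a finite set ordered by equality. The case of finite chains is Higman's lemma.

For $G\subseteq T$, let $T[G]$ be the tree obtained by *doubling* the nodes of $G$. That is, each $v\in G$ is replaced by two consecutive nodes $v^-<v^+$, both with the label of $v$.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. "Almost all" refers to $\mathcal U$. A *$\mathcal U$-tree* is a tree of finite sequences of integers, ordered by extension, in which the children of each non-leaf $t$ are the sequences $tn$ with $n$ ranging over some member of $\mathcal U$. The root need not be the empty sequence. A *large subtree* of $T$ is a $\mathcal U$-tree $T'\subseteq T$ with the same root, whose leaves are leaves of $T$.

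A labelled $\mathcal U$-tree is *stable* if, whenever $t<u$, we have $T_u\le T_{tn}$ for almost all $n$. We use stability in the following form.

> **(S)** If a morphism maps a tree $R$ into $T$ strictly above $t$, then $R\le T_{tn}$ for almost all $n$.

**Lemma 2.2.** *Let $T$ be a labelled $\mathcal U$-tree.*

(a) *Every finite colouring of the leaves of $T$ is constant on the leaves of some large subtree.*

(b) *If $T$ is stable and $T'$ is a large subtree, then $T\le T'$.*

(c) *Let $T$ be stable, $b\in\mathbb N$, and $R^1,\dots,R^N\le T_t$ with $N\ge1$. There is $w\ge t$, obtained from $t$ by appending integers larger than $b$ (possibly none), such that all $R^j\le T_w$ and $w$ has the same label as the root of some $R^j$.*

*Proof.* (a) By induction, make the cone at each child of the root monochromatic. One colour occurs for almost all children. Keep those children.

(b) We show $T_t\le T'_t$ by induction on $t\in T'$. Send $t$ to $t$. For each child $u$ of $t$ in $T$, choose $n$ with $tn\in T'$ and $T_u\le T_{tn}$, and use $T_{tn}\le T'_{tn}$.

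(c) Among the extensions $w$ of the stated form with all $R^j\le T_w$, take a maximal one. If its label differed from the labels of all the roots, every $R^j$ would be mapped strictly above $w$. Then (S) would contradict maximality. ∎

The next lemma splices several different morphisms into one morphism of a doubled tree.

**Lemma 2.3.** *Let $T$ be a $\mathcal U$-tree that is stable for a labelling $(c,d)$. Let $S$ be a tree with a labelling also denoted $c$, and let $G\subseteq S$ meet each branch in fewer than $N$ nodes. Suppose that $\phi_1,\dots,\phi_N:S\to T$ are $c$-morphisms and that, for each $v\in G$, the $N$ labels $d(\phi_j(v))$ are distinct. Then there is a $c$-morphism $S[G]\to T$.*

*Proof.* Let $S^j$ be $S$ with the labelling $(c,d)\circ\phi_j$. We prove the following statement by induction on $v\in S$. The lemma is the case where $v$ is the root.

> Let $J\subseteq\{1,\dots,N\}$ and $t\in T$. If $S^j_v\le T_t$ for all $j\in J$, and $G$ meets each branch of $S_v$ in fewer than $|J|$ nodes, then there is a $c$-morphism $S_v[G\cap S_v]\to T_t$.

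Lemma 2.2(c) gives $w\ge t$ with $c(w)=c(v)$ and $S_v^j\le T_w$ for $j\in J$. If $v\notin G$, send $v$ to $w$, and put $w'=w$ and $J'=J$.

If $v\in G$, then $|J|\ge2$ and the roots of the trees $S^j_v$ have distinct labels. So there is $J'\subseteq J$ with $|J'|=|J|-1$ such that $S^j_v$ is mapped strictly above $w$ for all $j\in J'$. By (S) and Lemma 2.2(c), there is $w'>w$ with $c(w')=c(v)$ and $S_v^j\le T_{w'}$ for $j\in J'$. Send $v^-$ to $w$ and $v^+$ to $w'$.

In either case, let $u$ be a child of $v$. By (S) there is $n$ with $S^j_u\le T_{w'n}$ for all $j\in J'$. Also $G$ meets each branch of $S_u$ in fewer than $|J'|$ nodes. The induction hypothesis defines the required map on the cone at $u$. ∎

The different morphisms will come from a sunflower lemma.

**Lemma 2.4.** *Let $P_0\in\mathcal U$, and let $I_p$ be a finite set for each $p\in P_0$. Let $\mathcal H(p,q)$ be sets of injections $I_p\to I_q$ that include the identities and are closed under composition. Order the pairs $(p,A)$ with $A\subseteq I_p$ by*
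$$(p,A)\le(q,B)\iff h(A)\subseteq B\text{ for some }h\in\mathcal H(p,q),$$
*and suppose that this is a wqo.*

*Then there are $P\subseteq P_0$ in $\mathcal U$ and sets $K_p\subseteq I_p$ $(p\in P)$, all of the same size, with the following property. For every $p\in P$ and $N\ge1$, for almost all $q$ there are $h_1,\dots,h_N\in\mathcal H(p,q)$ such that $h_j(K_p)=K_q$ for all $j$ and the sets $h_j(I_p\setminus K_p)$ are pairwise disjoint.*

*Proof.* Call a family $\mathbf H=(H_q)$ of sets $H_q\subseteq I_q$, defined for almost all $q$, *bounded* if $\sup_q|H_q|<\infty$. Put
$$D(\mathbf H)=\{z: z\le(q,I_q\setminus H_q)\text{ for almost all }q\}.$$
These sets are downward closed. The termwise union of two bounded families is bounded, and $D(\mathbf H\cup\mathbf H')\subseteq D(\mathbf H)\cap D(\mathbf H')$. Since the order is a wqo, there is a minimal set $D=D(\mathbf H^0)$ of this form. By the preceding inclusion, $D\subseteq D(\mathbf H)$ for every bounded $\mathbf H$.

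Let $z_p=(p,I_p\setminus H^0_p)$. Then $z_p\in D$ for almost all $p$. Otherwise, for almost all $p$ we would have $z_p\not\le z_q$ for almost all $q$. We could then choose $p_1,p_2,\dots$ with $z_{p_i}\not\le z_{p_j}$ for all $i<j$, which is impossible.

For each $p$ with $z_p\in D$, choose $K_p\subseteq I_p$ of least size with $(p,I_p\setminus K_p)\in D$. These sizes are bounded, so they are constant on some $P\in\mathcal U$. Let $\mathbf K=(K_p)_{p\in P}$. Since $D$ is downward closed, $D(\mathbf K)\subseteq D$, and hence $D(\mathbf K)=D$.

Fix $p\in P$. By minimality, $(p,(I_p\setminus K_p)\cup\{i\})\notin D(\mathbf K)$ for each $i\in K_p$. Thus, for almost all $q$, every $h\in\mathcal H(p,q)$ with $h(I_p\setminus K_p)\cap K_q=\emptyset$ maps $K_p$ into $K_q$. As the sizes agree, it maps $K_p$ onto $K_q$.

Suppose that $h^q_1,\dots,h^q_{j-1}$ have been chosen for almost all $q$. The family
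$$H_q=K_q\cup\bigcup_{l<j}h_l^q(I_p)$$
is bounded, so $(p,I_p\setminus K_p)\in D\subseteq D(\mathbf H)$. Hence for almost all $q$ there is $h_j^q\in\mathcal H(p,q)$ with $h_j^q(I_p\setminus K_p)\cap H_q=\emptyset$. After $N$ steps we are done. ∎

A *marking of length $m$* of a tree is a map $\lambda:T\to\{0,\dots,m\}$ whose nonzero values along every branch are exactly $1,2,\dots,m$, each once and in this order. A node $v$ is *unmarked* if $\lambda(v)=0$.

**Theorem 2.5 (Doubling).** *Every $\mathcal U$-tree with a labelling $c$ has a large subtree $T$ with a marking $\lambda$ such that, for the labelling $(c,\lambda)$, the tree $T$ is stable and*
$$T[\lambda^{-1}(0)]\le T.$$

*Proof.* If the tree has one node, mark it. Otherwise, let the children of the root be indexed by $p\in P_0\in\mathcal U$. By induction, the cone at the child $p$ has a large subtree $T^p$ with a marking $\lambda_p$, of length $m_p$, as in the theorem. The lengths $m_p$ may be unbounded, so we must dispose of most of the marks.

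Let $I_p=\{1,\dots,m_p\}$. Let $\mathcal H(p,q)$ consist of the maps $h:I_p\to I_q$ for which some $c$-morphism $\phi:T^p\to T^q$ satisfies
$$\lambda_q\circ\phi=h\circ\lambda_p,\qquad\text{where }h(0):=0.$$
These maps are strictly increasing. They include the identities and are closed under composition.

*The order in Lemma 2.4 is a wqo.* To a pair $(p,A)$ associate the tree $T^p$, labelled by $c$ and by which of the three sets $\{0\}$, $A$, $I_p\setminus A$ contains $\lambda_p(v)$. By Theorem 2.1, it suffices to show that a morphism $\phi$ from the tree of $(p,A)$ to that of $(q,B)$ yields $(p,A)\le(q,B)$.

Along each branch of $T^p$, the map $\phi$ induces a map of marks $h:I_p\to I_q$ with $h(A)\subseteq B$. By Lemma 2.2(a), $h$ is the same for all branches of some large subtree. On that subtree $\lambda_q\circ\phi=h\circ\lambda_p$. By Lemma 2.2(b), there is a $(c,\lambda_p)$-morphism of $T^p$ into that subtree. Composing it with $\phi$ shows that $h\in\mathcal H(p,q)$.

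*The new marking.* Take $P$ and $(K_p)$ from Lemma 2.4. Let $T$ consist of the root and the trees $T^p$, $p\in P$. Give the root the mark $1$. For $v\in T^p$, put $\lambda(v)=1+i$ if $\lambda_p(v)$ is the $i$-th element of $K_p$, and put $\lambda(v)=0$ if $\lambda_p(v)\notin K_p$. This is a marking, since all the $K_p$ have the same size.

*Stability.* Fix $p\in P$ and let $N=m_p+1$. For almost all $q$, Lemma 2.4 gives $h_1,\dots,h_N$, witnessed by morphisms $\phi_1,\dots,\phi_N:T^p\to T^q$. Each $h_j$ is strictly increasing and maps $K_p$ onto $K_q$, so each $\phi_j$ preserves $(c,\lambda)$. This proves stability at the root. Stability at the other nodes holds because, on $T^p$, the label $\lambda$ is a function of $\lambda_p$.

*Doubling.* Keep $p$, and fix one such $q\in P$. Put
$$Z_p=\lambda_p^{-1}(0),\qquad G_p=\lambda_p^{-1}(I_p\setminus K_p).$$
The set $G_p$ meets each branch in fewer than $N$ nodes. For $v\in G_p$, the values $\lambda_q(\phi_j(v))=h_j(\lambda_p(v))$ are distinct. Lemma 2.3, with $(c,\lambda)$ in place of $c$ and with $d=\lambda_q$, gives a $(c,\lambda)$-morphism $T^p[G_p]\to T^q$.

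By induction there is a $(c,\lambda_p)$-morphism $\psi:T^p[Z_p]\to T^p$. It satisfies $\psi^{-1}(G_p)=G_p$. Sending $v^\pm$ to $\psi(v)^\pm$ for $v\in G_p$, we obtain a morphism $T^p[Z_p\cup G_p]\to T^p[G_p]$. Hence $T^p[Z_p\cup G_p]\le T^q$ for the labelling $(c,\lambda)$.

Finally, $Z_p\cup G_p=T^p\cap\lambda^{-1}(0)$. Combining these morphisms for all $p\in P$, and fixing the root, gives $T[\lambda^{-1}(0)]\le T$. ∎

## 3. A matching theorem for coloured fronts

We identify finite subsets of $\mathbb N$ with their increasing enumerations. Write $s_{<i}=s\cap[1,i)$ and $s_{\le i}=s\cap[1,i]$. For sets, $A<B$ means that every element of $A$ is less than every element of $B$.

A *front* on an infinite set $M\subseteq\mathbb N$ is a family $\mathcal B$ of nonempty finite subsets of $M$ such that each infinite subset of $M$ has exactly one initial segment in $\mathcal B$. If $N\subseteq M$ is infinite, the members contained in $N$ form a front $\mathcal B|N$ on $N$. Nash-Williams' theorem [NW1] says that every finite colouring of $\mathcal B$ is constant on some $\mathcal B|N$. If $M\in\mathcal U$, the initial segments of members of $\mathcal B$ form a $\mathcal U$-tree whose set of leaves is $\mathcal B$.

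Let $F\subseteq s$. An *$F$-shift* is a strictly increasing map $\pi:J\to s$, with $J\subseteq s$, such that
$$\pi(i)\ge i\quad(i\in J),\qquad \pi(i)>i\quad(i\in J\cap F).$$
In particular, the identity on any subset of $s\setminus F$ is an $F$-shift. A map is *admissible* for $(s,F)$ if it is an $F$-shift or the identity on a subset of $F$. Restrictions of admissible maps are admissible.

**Theorem 3.1 (Matching).** *Let $\mathcal B$ be a front on $M$, let $\Sigma$ be finite, and let $c_s:s\to\Sigma$ be given for each $s\in\mathcal B$. There is $m$ such that, for every $b$, there are $s\in\mathcal B$ with $\min s>b$ and $F\subseteq s$ with $|F|\le m$ that satisfy the following.*

(a) *For every admissible $\pi:J\to s$ there is $t\in\mathcal B$ with*
$$s\cap t=\pi(J)\qquad\text{and}\qquad c_t(\pi(i))=c_s(i)\quad(i\in J).$$

(b) *If a colour is used at most once by each $c_t$, $t\in\mathcal B$, then any element of $s$ with that colour belongs to $F$.*

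*Proof.* Take $\mathcal U$ containing $M$, and consider the tree of initial segments of members of $\mathcal B$. By Lemma 2.2(a), we may make the colour $c_s(\min s)$ independent of the leaf $s$. Do the same for the next entry in the cone at each child of the root, and continue inductively. We obtain a large subtree with a labelling $c$ of its non-leaves such that
$$c_s(i)=c(s_{<i})\qquad\text{for all leaves }s\text{ and all }i\in s.$$
Give the leaves a new label. Apply Theorem 2.5 to get a large subtree $T$ and a marking $\lambda$ of length $m$. From now on, morphisms preserve $(c,\lambda)$. Let $\widetilde T_u$ denote the cone $T_u$ with its unmarked nodes doubled. Thus $\widetilde T_\emptyset\le T$.

For each $r\ge1$, the label $c$ is constant on $\lambda^{-1}(r)$. Indeed, this holds on a large subtree by Lemma 2.2(a), and $T$ maps into that subtree by Lemma 2.2(b).

For $u\in T$ put $F(u)=\{i\in u:\lambda(u_{<i})\ne0\}$, so $|F(u)|\le m$. We will take $s$ to be a leaf of $T$ and $F=F(s)$. Since $\widetilde T_\emptyset\le T$, the colour of an unmarked node occurs twice on some branch. This gives (b).

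We construct $s$ one entry at a time, starting from $u=\emptyset$ (with $\max\emptyset=0$). At the node $u$ we maintain, for each map $\pi:J\to u$ admissible for $(u,F(u))$, a node $t_\pi\in T$ with the following properties.

1. No entry of $t_\pi$ exceeds $\max u$, and $t_\pi\cap u=\pi(J)$. Also $c((t_\pi)_{<\pi(i)})=c(u_{<i})$ for $i\in J$.
2. If $J=\emptyset$, then $t_\pi=\emptyset$.
3. If $\pi$ is a nonempty $F(u)$-shift and $j=\max J$, then $\widetilde T_{u_{\le j}}\le T_{t_\pi}$.
4. If $\pi$ is the identity on a nonempty $J\subseteq F(u)$ and $j=\max J$, then the parent of $t_\pi$ has the same mark as $u_{<j}$.

Suppose that $u$ is not a leaf, and let $n$ denote the next entry, still to be chosen. An admissible map for $un$ whose range omits $n$ is admissible for $u$, and it keeps its node. Every other admissible map $\pi'$ for $un$ arises from an admissible $\pi:J\to u$ by adding a pair $i\mapsto n$. Here $i>\max J$, and either $i\in u$ or $i=n$. There are finitely many such descriptions, and they do not depend on the value of $n$.

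For each description we find a non-leaf $w\ge t_\pi$, by appending integers larger than $\max u$, such that $t_{\pi'}=wn$ works for almost all $n$.

*Case 1: $\pi'$ is a shift.* Let $v=u_{<i}$ if $i\in u$, and $v=u$ if $i=n$. Then $\widetilde T_v\le T_{t_\pi}$. This follows from property 3 if $J\ne\emptyset$, and from $\widetilde T_\emptyset\le T$ otherwise. Lemma 2.2(c) gives $w$ with $c(w)=c(v)$ and $\widetilde T_v\le T_w$.

If $i\in u$, then $\widetilde T_{u_{\le i}}$ is mapped strictly above $w$. By (S), $\widetilde T_{u_{\le i}}\le T_{wn}$ for almost all $n$.

If $i=n$, then $\pi'$ fixes $n$, so $u$ is unmarked and has been doubled. The cone $R$ at $u^+$ in $\widetilde T_u$ is mapped strictly above $w$. By (S), $R\le T_{wn}$ for almost all $n$. But $R$ contains $\widetilde T_{un}$ for *every* child $un$ of $u$. Hence $\widetilde T_{un}\le T_{wn}$ for almost all $n$, with the same $n$ on both sides. This is the purpose of the doubling.

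*Case 2: $\pi'$ is the identity on a subset of $F(un)$.* Then $i=n$ and $r=\lambda(u)\ne0$. By properties 2 and 4, all marks strictly below $t_\pi$ are less than $r$. So we can extend $t_\pi$, by integers larger than $\max u$, to a node $w$ with $\lambda(w)=r$. Then $c(w)=c(u)$.

In both cases $w$ has the label of a non-leaf, so it is a non-leaf. Choose $n>b$, larger than all entries used so far, such that $un$ and all the $wn$ lie in $T$ and the finitely many requirements above hold. Then properties 1–4 hold at $un$.

The construction stops at a leaf $s$. Extend each $t_\pi$ to a leaf $t$ by integers larger than $\max s$. Property 1 gives (a). ∎

## 4. From matchings to norm estimates

Let $(x_i)$ be a normalized weakly null sequence in $X$. Passing to a subsequence, we assume that it is basic with constant at most $3/2$. Thus $|a_i|\le3\|\sum_j a_jx_j\|$. Vectors are finitely supported unless stated otherwise.

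The first lemma is standard; compare [LT1].

**Lemma 4.1.** *Let $\mathcal B$ be a front on $M$, let $f_s\in B_{X^*}$ for $s\in\mathcal B$, and let $\gamma>0$. There is an infinite $N\subseteq M$ such that*
$$\sum_{i\in N\setminus s}|f_s(x_i)|\le\gamma\qquad(s\in\mathcal B|N).$$

*Proof.* Take $\mathcal U\ni M$. On the non-leaves of the tree of initial segments, define recursively $f_u=w^*\text{-}\lim_{n\to\mathcal U}f_{un}$. Choose $n_1<n_2<\cdots$ in $M$ so that every node $u\subseteq\{n_1,\dots,n_{k-1}\}$ satisfies $|f_u(x_{n_k})|\le\gamma2^{-k-1}$ and, if $u$ is not a leaf,
$$\sum_{j<k}|(f_{un_k}-f_u)(x_{n_j})|\le\gamma2^{-k-1}.$$
Let $N=\{n_k:k\ge1\}$. For $s\in\mathcal B|N$ and $i\in N\setminus s$,
$$f_s(x_i)=f_{s_{<i}}(x_i)+\sum_{n\in s,\ n>i}(f_{s_{\le n}}-f_{s_{<n}})(x_i).$$
Summing the moduli over $i$ gives the result. ∎

**Proposition 4.2.** *Let $H$ be finite, let $\mathcal B$ be a front on $M>H$, and let $\delta,\eta>0$. For each $s\in\mathcal B$ let $f_s\in B_{X^*}$, and let*
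$$v_s=z_s+\sum_{i\in s}a_s(i)x_i,\qquad z_s\in[x_i]_{i\in H},\qquad\|v_s\|\le1.$$
*Let $E_s\subseteq\{i\in s:|a_s(i)|\ge\delta\}$. Then there is $m$ such that, for every $b$, there are $s\in\mathcal B$ with $\min s>b$ and $F\subseteq s$ with $|F|\le m$ for which*
$$\Big|f_s\Big(z_s+\sum_{i\in J}a_s(i)x_{\pi(i)}\Big)\Big|\le1+\eta \tag{1}$$
*for all admissible $\pi:J\to s$ with $J\subseteq E_s$. If $\sup_t|E_t|<\infty$, we may also require $E_s\subseteq F$.*

*Proof.* Fix a small $\gamma>0$. The vectors $z_s$ lie in a bounded subset of a finite-dimensional space. By Nash-Williams' theorem and Lemma 4.1, we may shrink $M$ so that
$$\|z_s-z_t\|\le\gamma,\qquad\sum_{i\in M\setminus s}|f_s(x_i)|\le\gamma\qquad(s,t\in\mathcal B).$$

Partition the scalars of modulus at most $3$ into finitely many cells of diameter at most $\gamma\delta$. Colour $i\in E_s$ by the cell of $a_s(i)$, and give the elements of $s\setminus E_s$ one extra colour. If $\sup_t|E_t|<\infty$, let the colour of $i\in E_s$ also record its position in $E_s$. Take $m,s,F$ from Theorem 3.1. Part (b) of that theorem gives the last assertion.

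Let $\Lambda$ be the largest value of the left side of (1), attained at $\pi:J\to s$. All restrictions of $\pi$, including the empty one, are admissible. So every subsum of $\sum_{i\in J}a_s(i)f_s(x_{\pi(i)})$ has modulus at most $2\Lambda$. Separating real and imaginary parts by sign gives
$$\sum_{i\in J}|a_s(i)f_s(x_{\pi(i)})|\le8\Lambda.$$
Take $t$ from Theorem 3.1(a). Then $|a_t(\pi(i))-a_s(i)|\le\gamma|a_s(i)|$ for $i\in J$, and
$$f_s(v_t)=f_s(z_t)+\sum_{i\in J}a_t(\pi(i))f_s(x_{\pi(i)})+\sum_{i\in t\setminus s}a_t(i)f_s(x_i).$$
Since $|f_s(v_t)|\le1$, we get $\Lambda\le1+\gamma+8\gamma\Lambda+3\gamma$. For $\gamma$ small enough in terms of $\eta$, this gives $\Lambda\le1+\eta$. ∎

We will repeatedly use the following argument. Suppose that we want an infinite $N\subseteq M$ such that some inequality holds for all vectors supported in $H\cup N$, where we may assume $M>H$. If there is no such $N$, then each infinite subset of $M$ has a shortest nonempty initial segment $s$ such that $H\cup s$ carries a counterexample. These sets $s$ form a front. We fix one counterexample for each $s$ and call the result a *front of counterexamples*.

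As a first application we recover a known estimate of Schreier type; compare [CD, DOSZ].

**Lemma 4.3.** *Given a finite $H$, an infinite $M$, $r\in\mathbb N$ and $\eta>0$, there is an infinite $N\subseteq M$ with $N>H$ such that*
$$\|P_Hx+P_Ex\|\le(1+\eta)\|x\|$$
*whenever $x$ is supported in $H\cup N$, $E\subseteq N$ and $|E|\le r$.*

*Proof.* Otherwise take a front of counterexamples $(v_s,E_s)$ with $\|v_s\|=1$, and put $z_s=P_Hv_s$. Remove from $E_s$ the indices with $|a_s(i)|<\eta/(2r)$. Then $\|z_s+P_{E_s}v_s\|>1+\eta/2$. Let $f_s$ norm this vector. Proposition 4.2, with $\eta/2$ in place of $\eta$ and with $\pi$ the identity on $E_s\subseteq F$, gives a contradiction. ∎

We also use the usual *diagonalization*. Having chosen $k_1<\dots<k_n$, apply a statement such as Lemma 4.3 with $H=\{k_1,\dots,k_n\}$ to get $N_n\subseteq N_{n-1}$, and put $k_{n+1}=\min N_n$.

Diagonalize Lemma 4.3 with $r=n+1$ and $\eta=1/2$, and relabel the subsequence. Taking $n=\min E-1$ and using $\|P_n\|\le3/2$, we obtain
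$$\|P_Ex\|\le3\|x\|\qquad\text{whenever }|E|\le\min E. \tag{2}$$

By passing to a further subsequence, we also assume that $(x_i)$ generates a spreading model $(e_j)$. That is, for each $r$,
$$\Big\|\sum_{j=1}^rb_jx_{i_j}\Big\|\longrightarrow\Big\|\sum_{j=1}^rb_je_j\Big\|\qquad(i_1<\dots<i_r,\ i_1\to\infty), \tag{3}$$
uniformly for $|b_j|\le3$. Since $(x_i)$ is weakly null, $(e_j)$ is unconditional.

## 5. Proofs of the upper bounds

For a normalized basic sequence $(y_i)$, a constant $C\ge1$ and positive numbers $(\delta_n)_{n\ge0}$, consider the property
$$\|P_nx+P_Ex\|\le C\quad\text{if } x=\sum a_iy_i,\ \ \|x\|\le1,\ \ n\ge0,\ \ E\subseteq\{i>n:|a_i|\ge\delta_n\}. \tag{4}$$

**Lemma 5.1.** *If (4) holds with $\delta_n=\delta\eta/(n+1)$, then $(y_i)$ has property $Q(\delta,C+\eta)$.*

*Proof.* Taking $E=\emptyset$ bounds the basis constant. Let $\|x\|=1$, let $A$ be $\delta$-greedy for $x$, and put $\tau=\max_{j\notin A}|a_j|$. If $\tau=0$, then $P_Ax=x$. Otherwise let $n=\lfloor\eta/\tau\rfloor$ and $E=A\cap(n,\infty)$. On $E$ we have $|a_i|\ge\delta\tau\ge\delta_n$, and
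$$\|P_nx+P_Ex-P_Ax\|\le n\tau\le\eta.$$
So $\|P_Ax\|\le C+\eta$. For infinitely supported $x$, apply this to $P_lx$ and let $l\to\infty$. ∎

It therefore suffices to fix $0<\eta<1$ and an arbitrary positive sequence $(\delta_n)$, and to obtain (4) for a subsequence with $C=2+5\eta$ and for a block sequence with $C=1+8\eta$.

### Proof of Theorem A(1)

By diagonalization, it is enough to find an infinite $M_0$ with the following property.

> For every finite $H\subseteq M_0$, infinite $M\subseteq M_0$ and $\theta>0$, there is an infinite $N\subseteq M$ with $N>H$ such that $\|P_Hx+P_Ex\|\le2+5\eta$ whenever $x$ is supported in $H\cup N$, $\|x\|\le1$ and $E\subseteq\{i\in N:|a_i|\ge\theta\}$.

*Case 1: the norms $\|e_1+\dots+e_r\|$ are unbounded.* This is the case treated in [DKK, CD]. Take $M_0=\mathbb N$. By unconditionality, there is $r$ such that $\|\sum_{j\le r}b_je_j\|>4$ whenever all $|b_j|\ge\theta$. By (2) and (3), there is $b$ such that every vector in the unit ball has fewer than $r$ coefficients of modulus at least $\theta$ beyond $b$. Apply Lemma 4.3 to $M\cap(b,\infty)$.

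*Case 2: these norms are bounded.* Then there is $D$ with $\|\sum b_je_j\|\le D\max|b_j|$. For a finite scalar sequence $\beta=(b_j)$, write $\|\beta\|=\|\sum b_je_j\|$.

We claim that there is $r$ such that every finite sequence $\beta$ with entries of modulus at most $3$ has a subsequence $\beta'$ of length at most $r$ with $\|\beta'\|\ge\|\beta\|-\eta$.

If not, choose $\beta^1,\beta^2,\dots$ so that each violates the claim when $r$ is the largest length of its predecessors. Their norms are at most $3D$, so we may assume that the norms differ by at most $\eta/2$. Apply Higman's lemma to a finite partition of the scalars of modulus at most $3$ into cells of diameter at most $\eta/(2D)$. We get $k<l$ and a subsequence $\beta'$ of $\beta^l$ that has the same length as $\beta^k$ and is coordinatewise within $\eta/(2D)$ of it. Then
$$\|\beta'\|\ge\|\beta^k\|-\eta/2\ge\|\beta^l\|-\eta,$$
a contradiction. This proves the claim.

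Let $M_0$ be given by Lemma 4.3 for $H=\emptyset$ and this $r$. Then for every $m$ there is $b$ such that
$$\|P_Gx\|\le1+4\eta\quad\text{if }\operatorname{supp}x\subseteq M_0,\ \ \|x\|\le1,\ \ |G|\le m,\ \ G\subseteq(b,\infty). \tag{5}$$
Indeed, for large $b$, the claim and two applications of (3) give $G'\subseteq G$ with $|G'|\le r$ and $\|P_Gx\|\le\|P_{G'}x\|+3\eta$.

Suppose that the required property fails for some $H,M,\theta$. Take a front of counterexamples $(v_s,E_s)$, put $z_s=P_Hv_s$, and let $f_s$ norm $z_s+P_{E_s}v_s$. Take $m$ from Proposition 4.2, then $b$ from (5), and then $s$ and $F$. The identity on $E_s\setminus F$ is admissible, so
$$\|z_s+P_{E_s}v_s\|\le|f_s(z_s+P_{E_s\setminus F}v_s)|+\|P_{E_s\cap F}v_s\|\le(1+\eta)+(1+4\eta).$$
This is a contradiction. ∎

### Proof of Theorem A(2)

We use blocks on which a shift acts almost as multiplication by a scalar close to $1$. Geometric coefficients play a similar role in [G]. Put $\rho=1-\eta$ and choose $L\ge2$ with $\rho^L\le\eta$. For $B=\{i_1<\dots<i_L\}$ let
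$$y(B)=\sum_{j=1}^L\rho^{L-j}x_{i_j}.$$

*Claim.* For every finite $H$, infinite $M$ and $\theta>0$, there is an infinite $N\subseteq M$ with $N>H$ such that
$$\Big\|z+\sum_{k\in E}a_ky(B_k)\Big\|\le1+8\eta \tag{6}$$
whenever $z\in[x_i]_{i\in H}$, the sets $B_1<\dots<B_l$ are $L$-element subsets of $N$, $\|z+\sum_{k\le l}a_ky(B_k)\|\le1$, and $|a_k|\ge\theta$ for $k\in E$.

Suppose not, and take a front of counterexamples. For the counterexample attached to $s$, let $v_s=z+\sum_{k\le l}a_ky(B_k)$ and $E_s=\bigcup_{k\in E}B_k$, and let $f_s$ norm the vector in (6). Apply Proposition 4.2 with threshold $\theta\rho^L$. It gives $m$, and then $s,F$ with $\min s$ as large as we wish.

Let $I=\{k\in E:B_k\cap F\ne\emptyset\}$, so $|I|\le m$. Define $\pi$ to be the identity on $B_k$ for $k\in E\setminus I$. For $k\in I$, let $\pi$ send each element of $B_k$ except the last to the next element of $B_k$, and leave $\pi$ undefined on the last. This is an $F$-shift. For $k\in I$, it replaces $y(B_k)$ by
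$$\rho\,y(B_k)-\rho^Lx_{\min B_k}.$$
By (1), the norm in (6) is therefore at most
$$1+\eta+(1-\rho)\Big\|\sum_{k\in I}a_ky(B_k)\Big\|+\rho^L\Big\|\sum_{k\in I}a_kx_{\min B_k}\Big\|.$$
Both $\sum_{k\in I}a_ky(B_k)$ and $\sum_{k\in I}a_kx_{\max B_k}$ are coordinate projections of $v_s$. If $\min s\ge mL$, they have norm at most $3$ by (2). If $\min s$ is large enough, (3) then gives $\|\sum_{k\in I}a_kx_{\min B_k}\|\le4$. The total is at most $1+8\eta$. This contradiction proves the claim.

Now diagonalize. Having chosen $B_1<\dots<B_n$, apply the claim with $H=B_1\cup\dots\cup B_n$ and $\theta=\delta_n/L$ to get $N_n\subseteq N_{n-1}$. Let $B_{n+1}$ consist of the first $L$ elements of $N_n$. Since $0<\|y(B_k)\|\le L$, the vectors $y_k=y(B_k)/\|y(B_k)\|$ satisfy (4) with $C=1+8\eta$. ∎

### Proof of Theorem D

If the theorem fails, there is a front of counterexamples. It consists of vectors $v_s=\sum_{i\in s}a_s(i)x_i$ of norm at most $1$, functionals $f_s\in B_{X^*}$, and sets $E_s\subseteq\{i\in s:|f_s(x_i)|\ge\delta\}$, with
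$$|f_s(P_{E_s}v_s)|>2+\varepsilon.$$
Restrict the front using Lemma 4.1, with a small $\gamma$. Partition the scalars of modulus at most $1$ into finitely many cells of diameter at most $\gamma\delta$, and colour $i\in s$ by the cell of $f_s(x_i)$. Take $s,F$ from Theorem 3.1.

Let $\Lambda$ be the maximum of $|f_s(P_Jv_s)|$ over all $J$ contained in $E_s\cap F$ or in $E_s\setminus F$. For a maximizing $J$ we have $\sum_{i\in J}|a_s(i)f_s(x_i)|\le4\Lambda$. Theorem 3.1 gives $t$ with $s\cap t=J$ and
$$|f_t(x_i)-f_s(x_i)|\le\gamma|f_s(x_i)|\qquad(i\in J).$$
Comparing $f_s(P_Jv_s)$ with $f_t(v_s)$ gives $\Lambda\le1+4\gamma\Lambda+3\gamma$. For small $\gamma$ we get $|f_s(P_{E_s}v_s)|\le2\Lambda\le2+\varepsilon$, a contradiction. ∎

### Proof of Corollary C

Part (1) follows from Theorem A(1) and Theorem B, which is proved in the next section.

For (2), Rosenthal's $\ell_1$ theorem (see [D] for complex scalars) shows that the space contains either a normalized weakly null sequence or a copy of $\ell_1$. In the first case apply Theorem A(2). In the second, James's distortion theorem gives a normalized sequence $(1+\varepsilon)$-equivalent to the unit vector basis of $\ell_1$.

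For (3), we may normalize the sequence. Choose $D\ge1$ with
$$D^{-1}\max|a_i|\le\Big\|\sum a_ix_i\Big\|\le D\max|a_i|,$$
and take a subsequence with property $Q(\delta,2+\varepsilon/2)$. Split a finite set $E$ according to whether $|a_i|\ge\delta\max_j|a_j|$. This gives $\|P_E\|\le2+\varepsilon/2+\delta D^2$, and we take $\delta$ small. Optimality follows from Theorem B. ∎

## 6. The constant 2 is optimal

We now prove Theorem B. The construction combines Maurey–Rosenthal coding [MR], the periodic patterns behind the lower bound in [DOSZ], and repeated averages [AMT]. Fix an integer $k\ge2$, and put
$$R(n)=(2k)^{2^n+k},\qquad N(n)=2k^{k+3}R(n).$$
Note that $R(n)\ge k^k$ and $N(n+1)\ge3N(n)$.

### Repeated averages

Let $\mathcal A_0$ be the family of singletons, each carrying its point mass. Let $\mathcal A_j$ consist of the sets $A$ that are unions of $N(\min A)$ successive members of $\mathcal A_{j-1}$, and let $\mu_A$ be the average of the measures of these members. Each $\mathcal A_j$ is a front on $\mathbb N$, so the decomposition is unique. We say that members of $\mathcal A_j$ have *level* $j$. We have
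$$\sum_l\mu_{A_l}(B)\le2\qquad\text{if } A_1<A_2<\cdots\text{ and }B\text{ all have level }j, \tag{7}$$
$$\mu_A(B)\le\frac2{N(\min A)}\qquad\text{if }A\text{ has level }j\text{ and }B\text{ has level less than }j. \tag{8}$$

To see this, note that (7) is trivial for $j=0$. Next, (7) for $j-1$ gives (8) for $j$, since $B$ is contained in a set of level $j-1$. Finally, in (7) for $j$, at most one $A_l$ with $\min A_l\le\min B$ meets $B$. By (8), the others contribute at most $\sum_{n>\min B}2N(\min B)/N(n)\le1$.

### The norm

A *configuration* $\omega$ is a sequence of sets
$$Z<\{n\}<A_1<\dots<A_{kR(n)},$$
where $Z$ has level $k+2$ and the levels $j(l)$ of the *blocks* $A_l$ form the periodic word
$$(1^d\,2^d\cdots k^d)^{R(n)/d},\qquad d=(2k)^{\sum_{i\in Z}2^i}.$$
In the word, powers denote repetition. The number $d$ divides $R(n)$ and determines $Z$. Every infinite subset of $\mathbb N$ contains a configuration.

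Let $(u_i)$ be the unit vectors of $c_{00}$ and $(u_i^*)$ the coordinate functionals. Regard measures as functionals, and put
$$y_\omega=\sum_lk^{-j(l)}\mathbf 1_{A_l},\qquad g_\omega=\frac1{kR(n)}\sum_lk^{j(l)}\mu_{A_l},$$
$$x_\omega=-k^{-k-1}\mathbf 1_Z+u_n+y_\omega,\qquad f_\omega=k^{k+1}\mu_Z+u_n^*+g_\omega.$$
Define
$$\|x\|=\max\Big\{\|x\|_\infty,\ \sup_\omega|f_\omega(x)|\Big\}.$$
The coordinates of $f_\omega$ lie in $[0,1]$ and have sum at most $3k^{k+1}$. So $(u_i)$ is normalized and equivalent to the unit vector basis of $c_0$.

The set $W=\{n\}\cup\bigcup_lA_l$ is $1$-greedy for $x_\omega$. Moreover $\|x_\omega\|_\infty=1$, the coefficients on $W$ are at least $k^{-k}$, and
$$\|P_Wx_\omega\|\ge f_\omega(u_n+y_\omega)=2.$$
Theorem B therefore follows, with $k$ large and $\delta=k^{-k}$, once we prove
$$|f_\omega(x_{\omega'})|\le1+12/k\qquad\text{for all configurations }\omega,\omega'. \tag{9}$$

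### Proof of (9)

Use primes for the data of $\omega'$, and write $R=R(n)$. We use two observations.

- In a successive family of sets, at most one set with minimum at most $n'$ meets $W'$.
- If $A$ has level $j$ and $\min A>n'$, then by (8) the blocks of $\omega'$ of level less than $j$ have total $\mu_A$-measure at most $2kR(n')/N(n')=k^{-k-2}$.

Apply these to the $N(\min Z)$ sets of level $k+1$ that make up $Z$. We get
$$\mu_Z(W')\le\frac1{N(\min Z)}+k^{-k-2}\le2k^{-k-2}.$$
Hence $0\le k^{k+1}\mu_Z(u_{n'}+y_{\omega'})\le2/k$. Each of the three numbers
$$u_n^*(x_{\omega'}-u_{n'}),\qquad g_\omega(u_{n'}),\qquad k^{-k-1}g_\omega(\mathbf 1_{Z'})$$
has modulus at most $1/k$.

Next consider
$$g_\omega(y_{\omega'})=\frac1{kR}\sum_{l,l'}k^{j(l)-j'(l')}\mu_{A_l}(A'_{l'}).$$
The terms with $j'(l')>j(l)$ contribute at most $1/k$. By the two observations, those with $j'(l')<j(l)$ contribute at most $k^k/(kR)+k^kk^{-k-2}\le2/k$. The remaining terms sum to
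$$\Delta=\frac1{kR}\sum_{j(l)=j'(l')}\mu_{A_l}(A'_{l'})\in[0,1].$$
Altogether,
$$\Big|f_\omega(x_{\omega'})-\big(-\mu_Z(Z')+\mathbf 1_{\{n=n'\}}+\Delta\big)\Big|\le8/k. \tag{10}$$
If $n\ne n'$ or $Z=Z'$, the expression in parentheses lies in $[-1,1]$, and (9) follows. It remains to show that $\Delta\le4/k$ when $n=n'$ and $Z\ne Z'$.

In that case both words have length $kR$. Their run lengths are, in some order, $d_1$ and $d_2\ge2kd_1$. Call the corresponding configurations *fine* and *coarse*. The coarse word has $h=kR/d_2\le R/(2d_1)$ runs. The blocks in each run span an interval of $\mathbb N$, and these intervals $J_1<\dots<J_h$ are disjoint.

Let $b_r$ be the number of fine blocks whose convex hull meets $J_r$. For two families of pairwise disjoint intervals, the number of intersecting pairs is at most the total number of intervals. Thus $\sum_rb_r\le kR+h$. The $b_r$ blocks in question are consecutive, so at most $b_r/k+d_1$ of them have the level of the $r$-th coarse run. Hence the number of fine blocks that meet a coarse block of the same level is at most
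$$\frac{kR+h}{k}+hd_1\le R+2hd_1\le2R.$$
Each such fine block contributes at most $2$ to the sum defining $\Delta$. This is clear if it is one of the $A_l$, and follows from (7) if it is one of the $A'_{l'}$. Therefore $\Delta\le4R/(kR)=4/k$. Together with (10), this proves (9) and Theorem B. ∎
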